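\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{One geodesic tree determines the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the directed landscape is a.s.\ determined by its tree of semi-infinite geodesics in a single direction. Up to translation, reflection and KPZ scaling, it is even determined by the homeomorphism type of that tree. More precisely, in any coupling of two directed landscapes, every homeomorphism of the plane which carries one geodesic tree onto the other is one of these symmetries, and it also carries one landscape onto the other. The rigidity of the homeomorphism follows from deterministic conditions imposed on both trees, by the method that McEnteggart, Miller and Qian introduced for the conformal welding of SLE.
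\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

The \emph{directed landscape} of Dauvergne, Ortmann and Vir\'ag \cite{dov} is a random continuous function $\CL(x,s;y,t)$, defined for $x,y\in\R$ and $s<t$. It is the scaling limit of the passage time from $(x,s)$ to $(y,t)$ in several models of last passage percolation \cite{dov,dv}, and is expected to be the limit throughout the Kardar--Parisi--Zhang (KPZ) class. A continuous path $\gamma$ is a \emph{geodesic} if
\[ \CL(\gamma(r),r;\gamma(t),t)=\CL(\gamma(r),r;\gamma(s),s)+\CL(\gamma(s),s;\gamma(t),t)\quad\text{whenever } r<s<t. \]
By a \emph{ray} with top $(\gamma(t),t)$ we mean the graph $\{(\gamma(s),s):s\le t\}$ of a continuous function. The geodesic rays with $\gamma(s)/s\to0$ as $s\to-\infty$ coalesce with one another. We call the collection $\CT$ of these rays the \emph{geodesic tree}. (Any other fixed direction reduces to this one by a shear.) The tree records the shapes of some of the geodesics and none of their lengths. This raises two questions. (i) Can $\CL$ be recovered from $\CT$? (ii) Can $\CT$ be recovered from its homeomorphism type? We answer both affirmatively.

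The tree has been studied in depth. Its existence and its Busemann function are treated in \cite{rv1,bss}. Bhatia \cite{bh1} showed that it is interlocked with a dual tree of interfaces, and Basu and Bhatia \cite{bb} constructed the Peano curve which runs between the two. The results closest to question (i) are those of Rahman and Vir\'ag \cite{rv2}, who reconstruct $\CL$ from semi-infinite geodesics using more than one direction, and of Bhatia \cite{bh2}, who showed that $\CL$ is determined by its geometry off a single interface. As far as we know, it has remained open whether one direction is enough, and question (ii) has not been answered.

The two questions have counterparts in conformally invariant geometry. Duplantier, Miller and Sheffield \cite{dms} proved that a Liouville quantum gravity surface is determined by a mated pair of trees, and Holden and Sun \cite{hs} proved a Euclidean version. Both results take the lengths along the trees as given. Yearwood \cite{y} showed that the homeomorphism type of $\mathrm{SLE}_\kappa$, $\kappa>4$, is random.

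Our starting point is the work of McEnteggart, Miller and Qian \cite{mmq} on uniqueness of conformal welding. They observed that a homeomorphism which maps one typical SLE curve to another can be controlled by using the regularity of \emph{both} curves. One covers the curve by small boxes, bounds the number of boxes with a large image by counting on the image side, and concludes that the boxes contribute nothing to the variation of the map along a typical line. We use this mechanism to show that a homeomorphism between geodesic trees preserves horizontal lines. A second comparison of box counts with increments, this time for two landscapes which share a tree, answers question (i). There we sum the increments with the Efron--Stein inequality, an idea taken from \cite{dms}. The influence of a thin time strip on $\CL$ was studied for a different purpose by Himwich and Parekh \cite{hp}.

\subsection{Main results}

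Let $\CA$ be the group of maps
\[ g(x,t)=(\pm\lambda^2x+x_0,\ \lambda^3t+t_0),\qquad \lambda>0,\quad x_0,t_0\in\R. \]
It acts on landscapes by $(g\CL)(g(p);g(q))=\lambda\CL(p;q)$. This action preserves the law of $\CL$, and the geodesic tree of $g\CL$ is $g(\CT)$. We write $\varphi(\CT)=\wt\CT$ when $\varphi$ maps the rays of $\CT$ bijectively to the rays of $\wt\CT$.

\begin{theorem}\label{thm:main}
Let $\CL,\wt\CL$ be directed landscapes, coupled in any way, with geodesic trees $\CT,\wt\CT$. Almost surely, every homeomorphism $\varphi\colon\R^2\to\R^2$ with $\varphi(\CT)=\wt\CT$ belongs to $\CA$ and satisfies $\varphi\CL=\wt\CL$.
\end{theorem}

No regularity or measurability is assumed of $\varphi$. One half of the theorem is the answer to question (i), which we state separately.

\begin{theorem}\label{thm:meas}
The directed landscape $\CL$ is a.s.\ equal to a measurable function of its geodesic tree $\CT$.
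\end{theorem}

In last passage percolation with continuous weights the tree does not determine the weights, so Theorem~\ref{thm:meas} is a feature of the scaling limit. Our proof shows along the way that $\CT$ determines its Busemann function. We do not settle whether the Busemann function alone, without the tree, determines $\CL$.

The other half of Theorem~\ref{thm:main} comes from a deterministic statement. Let $\CT$ be a collection of rays such that every point is the top of at least one of them. Assume that for $s<t$ the rays with top $(y,t)$ have a largest position $Z_{s,t}(y)$ at time $s$, and that $Z_{s,t}$ is nondecreasing. We call such a collection a \emph{ray system}, and use the following notation.
\begin{enumerate}
\item For $K$ compact, $N_\eps(K)$ is the largest number of pairwise disjoint sets, each of which is the part between times $t-\eps$ and $t$ of a ray of $\CT$ with top $(y,t)\in K$.
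\item $n_{s,t}(a,b)$ is the number of values taken by $Z_{s,t}$ on $[a,b]$.
\end{enumerate}
Fix $c_*\in(0,\infty)$ and a sequence $\eps_k\downarrow0$, and consider the following hypotheses.

\begin{enumerate}
\item[\textbf{H1}] \textbf{Few disjoint branches.} For every compact $K$, we have $\eps^2N_\eps(K)\to0$ as $\eps\to0$.
\item[\textbf{H2}] \textbf{Homogeneous coalescence.} All the numbers $n_{s,t}(a,b)$ are finite, and:
\begin{enumerate}[(i)]
\item for all $s<t$, we have $n_{s,t}(0,R)/R\to c_*(t-s)^{-2/3}$ as $R\to\infty$;
\item for a.e.\ $t$, all $r>0$ and all $a<b$, we have $(r\eps_k)^{2/3}n_{t-r\eps_k,t}(a,b)\to c_*(b-a)$;
\item for a.e.\ pair $s<t$, we have $R^{-1}\int_0^R(Z_{s,t}(y)-y)\,dy\to0$ as $R\to\infty$.
\end{enumerate}
\end{enumerate}

\begin{theorem}\label{thm:general}
Suppose that the ray systems $\CT$ and $\wt\CT$ both satisfy H1 and H2, with the same $c_*$ and $(\eps_k)$. Then every orientation-preserving homeomorphism $\varphi$ of $\R^2$ with $\varphi(\CT)=\wt\CT$ belongs to $\CA$.
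\end{theorem}

\subsection{Outline}

Section~\ref{sec:review} collects the known facts that we use. We prove Theorem~\ref{thm:general} in Section~\ref{sec:general} and verify its hypotheses for the geodesic tree in Section~\ref{sec:check}. Section~\ref{sec:meas} contains the proof of Theorem~\ref{thm:meas}, which does not depend on Sections~\ref{sec:general} and~\ref{sec:check}, and the deduction of Theorem~\ref{thm:main}.

\section{The directed landscape and its geodesic tree}\label{sec:review}

All Brownian motions below are two-sided and have variance $2$ per unit length. They may have a drift and an additive constant. The constants $c,C>0$ may change from line to line.

\subsection{Directed landscape review}

Write $S(x,y)=\CL(x,0;y,1)$.

\begin{enumerate}
\item[\textbf{F1}] For $r<s<t$ we have $\CL(x,r;y,t)=\max_z(\CL(x,r;z,s)+\CL(z,s;y,t))$. The restrictions of $\CL$ to time intervals with disjoint interiors are independent. The law of $\CL$ is $\CA$-invariant and is mixing under horizontal translations. The law of the process $S(x,y)+(x-y)^2$ is invariant under translations of $x$ alone. Finally,
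\[ S(x,y)+S(x',y')\ge S(x,y')+S(x',y)\quad\text{for } x\le x',\ y\le y'. \]
See \cite{dov,dv}, and \cite{bss} for the mixing.

\item[\textbf{F2}] There is a random $\xi$ with $\p[\xi>r]\le Ce^{-cr^{3/2}}$ such that for all $x,y$ we have $|S(x,y)+(x-y)^2|\le\xi\log^2(2+|x|+|y|)$ \cite[Corollary~10.7]{dov}.

\item[\textbf{F3}] On $[-1,1]$, the law of $S(\cdot,0)-S(0,0)$ has a density with respect to driftless Brownian motion which lies in $L^q$ for every $q<\infty$ \cite{chh}.

\item[\textbf{F4}] Let $U,U'$ be bounded by $1$ and measurable with respect to the restrictions of $S$ to $[-R,R]^2$ and $[7R,9R]^2$, respectively. Then $|\Cov(U,U')|\le C_kR^{-k}$ for every $k$.
\end{enumerate}

For spatial mixing estimates such as F4, see \cite{hp}. The form above is inherited from last passage percolation, which converges to $\CL$ jointly with its geodesics \cite{dov,dv}. By planarity, the two families of passage times agree with functions of disjoint sets of weights, unless one of the four geodesics from $(x,0)$ to $(x,1)$ with $x\in\{-R,R,7R,9R\}$ deviates from $x$ by more than $R$. In the limit this has superpolynomially small probability. The resulting bound for continuous $U,U'$ extends to measurable ones by approximation.

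\subsection{Evolutions and semi-infinite geodesics}

The \emph{evolution} from time $s_0$ of a continuous function $b$ of at most linear growth is given by $h(\cdot,s_0)=b$ and
\[ h(y,t)=\max_x\big(b(x)+\CL(x,s_0;y,t)\big),\qquad t>s_0. \]
For $s_0\le s<t$, the value $h(y,t)$ is also the maximum of $h(\cdot,s)+\CL(\cdot,s;y,t)$. Let $Z^h_{s,t}(y)$ be the largest maximizer. We use the following standard consequences of F1. The smallest and largest maximizers are nondecreasing in $y$, the map $Z^h_{s,t}$ is right-continuous, and
\begin{equation}\label{eq:comp}
Z^h_{r,t}=Z^h_{r,s}\circ Z^h_{s,t}\quad\text{for } r<s<t.
\end{equation}
If $f,h$ are two evolutions and $f-h$ is nondecreasing in space at the initial time, then it is so at all later times, and $Z^f\ge Z^h$. A Brownian motion plus an independent continuous function has a.s.\ at most one maximizer, so in the Brownian setting below the maximizer is a.s.\ unique for each fixed $(s,t,y)$.

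Let $b,B$ be independent Brownian motions with drifts $\mu_1<\mu_2$, and set
\begin{equation}\label{eq:pair}
f(x)=b(x)+\sup_{u\le x}(B-b)(u).
\end{equation}
A pair of functions whose increments have the same joint law as those of $(b,f)$ is a \emph{stationary pair} with drifts $\mu_1,\mu_2$. This is a two-point marginal of the stationary horizon \cite{bu,bss}.

\begin{enumerate}
\item[\textbf{F5}] The function $f$ is a Brownian motion with drift $\mu_2$, and $(f(-\,\cdot),b(-\,\cdot))$ is a stationary pair with drifts $-\mu_2,-\mu_1$. If a stationary pair is independent of $\CL$, then at each later time its evolutions form a stationary pair with the same drifts \cite{bss}.

\item[\textbf{F6}] There is a continuous function $W$ on $\R^2$ with $W(0,0)=0$, the \emph{Busemann function}, whose increments are an $\CA$-equivariant function of $\CL$. For each $s$, the increments of $W(\cdot,s)$ are those of a driftless Brownian motion and depend only on $\CL$ before time $s$. After time $s$, $W$ is the evolution of $W(\cdot,s)$. Almost surely, for all $s<t$ and $y$, the positions at time $s$ of the rays of $\CT$ with top $(y,t)$ are exactly the maximizers of $W(\cdot,s)+\CL(\cdot,s;y,t)$ \cite{rv1,bss}. Thus $\CT$ is a ray system, with $Z=Z^W$.

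\item[\textbf{F7}] We have $\p[Z_{0,1}(0)\ne Z_{0,1}(\delta)]\le C\delta$ for all $\delta>0$.
\end{enumerate}

Fact F7 is the coalescence estimate of Basu, Sarkar and Sly \cite{bass} for exponential last passage percolation. The semi-infinite geodesics of that model converge to those of $\CL$ \cite{bh1}, and the bound passes to the limit because the event is open.

\begin{lemma}\label{lem:disp}
Let $b$ be a Brownian motion with drift $\mu\in[-m,m]$, independent of $\CL$. Let $\eps\le1$, and let $z$ be the maximizer of $b+\CL(\cdot,0;y,\eps)$. Then $\E[z-y]=\mu\eps/2$ and
\[ \p[|z-y|>r\eps^{2/3}]\le C\exp(-cr^{11/4})\quad\text{for all } r>0, \]
where $c,C$ depend only on $m$.
\end{lemma}

\begin{proof}
For the tail bound we may take $y=0$, $b(0)=0$ and $\eps=1$, since rescaling multiplies the drift by $\eps^{1/3}$. By F2, $b(z)\ge z^2-2\xi\log^2(2+|z|)$. Hence if $r$ is large and $|z|>r$, then either $\xi\ge r^2/(4\log^2(2+r))$, or $b(x)\ge x^2/2$ for some $|x|\ge r$. The first event has probability at most $C\exp(-cr^3/\log^3r)$ and the second at most $Ce^{-cr^3}$.

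For the mean, note that $\mu x-(x-y)^2/\eps$ and $-(x-y-\mu\eps/2)^2/\eps$ differ by a constant. By F1, $z-\mu\eps/2$ therefore has the law of the maximizer for $\mu=0$, which is symmetric about $y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

Throughout this section $\CT,\wt\CT,\varphi$ are as in Theorem~\ref{thm:general}. Quantities associated with $\wt\CT$ carry a tilde.

\subsection{Outline of the proof}

Let $\tau(p)$ be the time coordinate of $\varphi(p)$. Since $\varphi$ maps rays to rays, $\tau$ decreases strictly as one moves down a ray of $\CT$. The main step uses only H1.

\begin{proposition}\label{prop:horizontal}
The function $\tau$ is constant on every horizontal line.
\end{proposition}

Given this, the three parts of H2 identify in turn the action of $\varphi$ on time, its action on each line, and the relative shift of the lines.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
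By Proposition~\ref{prop:horizontal} we can write $\varphi(x,t)=(\psi_t(x),\tau(t))$, where $\tau$ is an increasing homeomorphism of $\R$. Each $\psi_t$ is a homeomorphism of $\R$, and it is increasing because $\varphi$ preserves orientation. Consequently
\begin{equation}\label{eq:conj}
\wt Z_{\tau(s),\tau(t)}\circ\psi_t=\psi_s\circ Z_{s,t},\qquad
\wt n_{\tau(s),\tau(t)}(\psi_t(a),\psi_t(b))=n_{s,t}(a,b).
\end{equation}

Take $a=0$ and $b=R\to\infty$, and apply H2(i) on both sides. This gives
\[ \lim_{R\to\infty}\frac{\psi_t(R)}{R}=\Big(\frac{\tau(t)-\tau(s)}{t-s}\Big)^{2/3}\quad\text{for all } s<t. \]
The left side does not depend on $s$, so $\tau$ is affine on $(-\infty,t]$ for every $t$. Thus $\tau(t)=\lambda^3t+t_0$ for some $\lambda>0$. In particular $\tau$ preserves null sets.

For a.e.\ $t$ we may now apply H2(ii) to $\CT$ at time $t$ with $r=1$, and to $\wt\CT$ at time $\tau(t)$ with $r=\lambda^3$. By \eqref{eq:conj} we get $\psi_t(b)-\psi_t(a)=\lambda^2(b-a)$. By continuity, $\psi_t(x)=\lambda^2x+\beta(t)$ for all $x,t$, with $\beta$ continuous.

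The first identity in \eqref{eq:conj} now reads
\[ \wt Z_{\tau(s),\tau(t)}(\psi_t(y))-\psi_t(y)=\lambda^2(Z_{s,t}(y)-y)+\beta(s)-\beta(t). \]
Averaging over $y\in[0,R]$ and using H2(iii) on both sides, we find that $\beta(s)=\beta(t)$ for a.e.\ pair $s<t$. Hence $\beta$ is constant and $\varphi\in\CA$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:horizontal}}

Fix $R>0$ and let $K=[-R,R]^2$ and $J_t=[-R,R]\times\{t\}$. Let $\omega(t)$ be the length of the interval $\tau(J_t)$. It is a continuous function of $t$, and we must show that it vanishes on $[-R,R]$.

Fix $\eps>0$. For each $p\in K$ choose a ray of $\CT$ with top $p$. Follow it downward until either the time coordinate or $\tau$ has decreased by $\eps$, and call the resulting closed arc $\sigma(p)$. Then either $\sigma(p)$ is an arc of the kind counted by $N_\eps(K)$, or $\varphi(\sigma(p))$ is an arc of the kind counted by $\wt N_\eps(\varphi(K))$. A family of pairwise disjoint arcs $\sigma(p)$ therefore has at most $N_\eps(K)+\wt N_\eps(\varphi(K))$ members.

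For each $t\in2\eps\Z\cap[-R,R]$, take a maximal set $Q_t\subseteq J_t$ of points whose arcs are pairwise disjoint. If $p\in J_t$, then $\sigma(p)$ meets $\sigma(q)$ for some $q\in Q_t$, and so $|\tau(p)-\tau(q)|\le\eps$. It follows that $\omega(t)\le2\eps|Q_t|$. Arcs which start at different levels of $2\eps\Z$ are disjoint, because each spans a time interval of length at most $\eps$. Hence
\[ 2\eps\sum_{t\in2\eps\Z\cap[-R,R]}\omega(t)\le4\eps^2\big(N_\eps(K)+\wt N_\eps(\varphi(K))\big). \]
As $\eps\to0$, the left side tends to $\int_{-R}^R\omega(t)\,dt$. The right side tends to $0$ by H1, applied to both ray systems. \qed

\section{Checking the hypotheses for the geodesic tree}\label{sec:check}

In this section $\CT$ is the geodesic tree. We begin with two facts which are needed for both hypotheses.

\begin{lemma}\label{lem:intensity}
There is $c_*\in(0,\infty)$ such that $\E[n_{s,t}(a,b)]=1+c_*(b-a)(t-s)^{-2/3}$ for all $s<t$ and $a<b$.
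\end{lemma}

\begin{proof}
By F7, the expected number of values of $Z_{0,1}$ on $2^{-k}\Z\cap[0,1]$ is at most $1+C$. Letting $k\to\infty$ and using right-continuity gives $c_*:=\E[n_{0,1}(0,1)]-1<\infty$. So $Z_{0,1}$ is a step function, and $n_{0,1}(a,b)-1$ is its number of jumps in $(a,b]$. The process $Z_{0,1}(y)-y$ is stationary, so $Z_{0,1}$ is not constant and $c_*>0$. The general formula follows by translation and scaling.
\end{proof}

\begin{lemma}\label{lem:barrier}
Almost surely, rays of $\CT$ with tops in a compact set stay in a compact set during any bounded time interval, and $Z_{s,t}(y)/y\to1$ as $y\to\infty$ for all $s<t$.
\end{lemma}

\begin{proof}
Fix $T\in\N$. For each $j\in\Z$, the ray with top $(j,T)$ is a.s.\ unique. By F6, any other ray which meets it must follow it from then on, so it cannot be crossed. Call $j$ good if this ray stays within distance $D$ of $j$ during $[-T,T]$, where $D$ is chosen so that this has positive probability. By the ergodic theorem, the good integers have positive density in both directions. In particular the ratio of consecutive good integers tends to $1$. Both claims follow, for times in $[-T,T]$, by trapping an arbitrary ray between the rays of good integers.
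\end{proof}

\subsection{Hypothesis H1}

\begin{lemma}\label{lem:H1}
The geodesic tree a.s.\ satisfies H1.
\end{lemma}

\begin{proof}
Since $N_\eps(K)$ is monotone in $\eps$, it is enough to consider $\eps=2^{-k}$. By Lemma~\ref{lem:barrier}, there is $R\in\N$ such that all the arcs counted by $N_\eps(K)$, $\eps\le1$, lie in $[-R,R]^2$. Each arc crosses a strip $\R\times[s,t]$ with $s\in\frac\eps2\Z$ and $t=s+\eps/2$.

Suppose that $\ell$ disjoint arcs cross the same strip. Let $y_1<\dots<y_\ell$ be their positions at time $t$ and $z_1<\dots<z_\ell$ their positions at time $s$. Between $y_i$ and $y_{i+1}$ there is a rational point, for which the maximizer is unique. By monotonicity of the maximizers, $z_i\le Z_{s,t}(y_i)\le z_{i+1}$. Hence $Z_{s,t}(y_i)<Z_{s,t}(y_{i+2})$, and $\ell\le2n_{s,t}(-R,R)$.

For deterministic $R$, the sum of $n_{s,t}(-R,R)$ over the $O(R/\eps)$ relevant strips has mean $O(\eps^{-5/3})$ by Lemma~\ref{lem:intensity}. By Markov's inequality and the Borel--Cantelli lemma, this sum is a.s.\ at most $\eps^{-11/6}$ for all large $k$. This holds for all $R\in\N$ at once, which proves the lemma.
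\end{proof}

\subsection{Hypothesis H2}

\begin{lemma}\label{lem:H2}
There is a deterministic sequence $\eps_k\downarrow0$ for which the geodesic tree a.s.\ satisfies H2, with $c_*$ as in Lemma~\ref{lem:intensity}.
\end{lemma}

\begin{proof}
For rational $s<t$, finiteness and (i) follow from Lemma~\ref{lem:intensity} and the ergodic theorem. If $s'<s<t<t'$, then \eqref{eq:comp} gives
\[ n_{s',t'}(a,b)\le n_{s,t}(Z_{t,t'}(a),Z_{t,t'}(b)). \]
We apply this with rational intervals which approximate a given time interval from inside and from outside. Together with Lemma~\ref{lem:barrier}, it gives finiteness and (i) for all real $s<t$.

For (ii), fix $t$ and rational $r,a,b$. By scaling and the $L^1$ ergodic theorem, $(r\eps)^{2/3}n_{t-r\eps,t}(a,b)$ tends to $c_*(b-a)$ in $L^1$ as $\eps\to0$, at a rate which does not depend on $t$. By a diagonal argument we can choose $(\eps_k)$ so that the $L^1$ errors are summable for all rational $r,a,b$. By Fubini's theorem, a.s.\ the convergence holds for a.e.\ $t$ and all rational $r,a,b$. It extends to real values because $n_{t-r\eps,t}(a,b)$ is monotone in each of $r,a,b$.

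Finally, $Z_{s,t}(y)-y$ is integrable with mean zero by Lemma~\ref{lem:disp} and scaling. So (iii) follows from the ergodic theorem and Fubini's theorem.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:meas}}\label{sec:meas}

\subsection{Outline of the proof}

Let $\CF$ be the $\sigma$-algebra generated by the variables $Z_{s,t}(y)$ with $s,t,y$ rational. All $\sigma$-algebras are completed, and by continuity of the rays and right-continuity in $y$, the variable $Z_{s,t}(y)$ is $\CF$-measurable for each fixed real $s,t,y$. Theorem~\ref{thm:meas} asserts that $\CL$ is $\CF$-measurable. It follows from two propositions.

\begin{proposition}\label{prop:busemann}
The Busemann function $W$ is $\CF$-measurable.
\end{proposition}

\begin{proposition}\label{prop:onesided}
Fix $s<t$. Let $b$ be a Brownian motion with any drift, whose increments are independent of $\CL$ after time $s$, and let $h$ be its evolution from time $s$. Let $\CG$ be generated by $b$ and the functions $h(\cdot,r')$ and $Z^h_{r,r'}$ for $s\le r<r'\le t$. Then for all $a,y\in\R$ the variables
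\[ P^+(a,y)=\max_{x\ge a}\big(b(x)+\CL(x,s;y,t)\big),\qquad P^-(a,y)=\max_{x\le a}\big(b(x)+\CL(x,s;y,t)\big) \]
are $\CG$-measurable.
\end{proposition}

Proposition~\ref{prop:busemann} is close in spirit to the results of \cite{rv2}; we give a direct proof in Section~\ref{sec:busemann}. The main work is Proposition~\ref{prop:onesided}, which is proved in Sections~\ref{sec:resample} and~\ref{sec:crossing}. To isolate a single value of $\CL$ we apply it twice, once on each side.

\begin{proof}[Proof of Theorem~\ref{thm:meas}]
Let $P^+_{s,t}$ be the function $P^+$ associated with $b=W(\cdot,s)$. It is continuous, and it is $\CF$-measurable by Propositions~\ref{prop:busemann} and~\ref{prop:onesided}. Suppose that $M$ is continuous, nondecreasing and of at most linear growth. Then the two functions
\begin{equation}\label{eq:two}
x\mapsto M(x)+W(x,s)+\CL(x,s;y,t)\quad\text{and}\quad x\mapsto M(x)+P^+_{s,t}(x,y)
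\end{equation}
have the same maximum and the same largest maximizer. Indeed, the second dominates the first, and its value at $x$ is at most the value of the first at some $x'\ge x$.

Fix $\theta>0$ and let $h$ be the evolution from time $0$ of $W(x,0)+\theta x$. Taking $s=0$ and $M(x)=\theta x$ in \eqref{eq:two} shows that $h(\cdot,t)$ is $\CF$-measurable for all $t>0$. Taking next the nondecreasing function $M=h(\cdot,s)-W(\cdot,s)$ shows that $Z^h_{s,t}$ is $\CF$-measurable for all $0\le s<t$. Now $h(\cdot,0)$ is a Brownian motion with drift $\theta$, so Proposition~\ref{prop:onesided} applies to $h$. It shows that
\[ \max_{x\le a}\big(W(x,0)+\theta(x-a)+\CL(x,0;y,1)\big) \]
is $\CF$-measurable. As $\theta\to\infty$ this decreases to $W(a,0)+\CL(a,0;y,1)$. Hence $\CL(a,0;y,1)$ is $\CF$-measurable. The same argument applies to any time interval, and $\CL$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
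Let $\rho(x,t)=(-x,t)$. By Lemmas~\ref{lem:H1} and~\ref{lem:H2}, each of $\CT$, $\wt\CT$ and $\rho(\wt\CT)$ a.s.\ satisfies H1 and H2. Applying Theorem~\ref{thm:general} to $\varphi$ or to $\rho\circ\varphi$ shows that $\varphi\in\CA$.

Since $\varphi$ may be random, the second assertion needs an averaging argument. By Theorem~\ref{thm:meas} there is a measurable map $\Phi$ with $\CL=\Phi(\CT)$ a.s. By $\CA$-invariance and Fubini's theorem, a.s.\ we have
\[ g\CL=\Phi(g(\CT))\quad\text{and}\quad g\wt\CL=\Phi(g(\wt\CT))\quad\text{for Haar-a.e.\ } g\in\CA. \]
Right multiplication by $\varphi$ preserves null sets. So there is $g$ such that the first identity holds for $g\varphi$ and the second for $g$. Then $g\varphi\CL=\Phi(g\varphi(\CT))=\Phi(g(\wt\CT))=g\wt\CL$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:busemann}}\label{sec:busemann}

Let $b=W(\cdot,0)$. Fix $a<a'$, and for $\eps\le1$ set
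\[ \Psi_\eps=\frac2\eps\int_a^{a'}(Z_{0,\eps}(y)-y)\,dy. \]
We will show that $\Psi_\eps\to b(a')-b(a)$ weakly in $L^2$.

\emph{Step 1: $\Psi_\eps$ is bounded in $L^2$.} It has mean zero, and by stationarity and scaling,
\[ \Var(\Psi_\eps)\le4(a'-a)\int_\R|\Cov(Z_{0,1}(0),Z_{0,1}(u))|\,du. \]
Let $u=8R$ with $R\ge1$. Replace $Z_{0,1}(0)$ and $Z_{0,1}(u)$ by the maximizers over $[-R,R]$ and $[7R,9R]$, respectively. By Lemma~\ref{lem:disp}, this changes the covariance by a superpolynomially small amount. Given $b$, the covariance of the restricted maximizers is superpolynomially small by F4. Their conditional means given $b$ are independent, since they depend on disjoint increments of $b$. So the integral is finite.

\emph{Step 2: the weak limit.} For a compactly supported step function $\chi$, let $\CE(\chi)=\exp(\int\chi\,db-\int\chi^2)$. Consider the products $\CE(\chi)U$, where $U$ is a bounded function of $\CL$ restricted to the time interval $[\eta,1]$ for some $\eta>0$. They span a dense subspace of the $L^2$ functions of $b$ and of $\CL$ restricted to $[0,1]$. When $\eps<\eta$, the variable $U$ is independent of $(b,\Psi_\eps)$. By Step 1 it therefore suffices to prove that
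\begin{equation}\label{eq:weak}
\E[\Psi_\eps\CE(\chi)]\to2\int_a^{a'}\chi(y)\,dy=\E[(b(a')-b(a))\CE(\chi)].
\end{equation}

Weighting by $\CE(\chi)$ gives $b$ the drift $2\chi$. Let $z^\chi(y)$ be the value of $Z_{0,\eps}(y)$ after this drift has been added. It lies between the maximizers for the constant drifts $\pm2\|\chi\|_\infty$. By Lemma~\ref{lem:disp}, $|\E[z^\chi(y)-y]|\le\|\chi\|_\infty\eps$. Suppose that $\chi$ is constant on a neighborhood of $y$. Then $z^\chi(y)$ equals the maximizer for the constant drift $2\chi(y)$, unless one of the two leaves that neighborhood. By the same comparison and Lemma~\ref{lem:disp}, this exception contributes $o(\eps)$ to the mean. So $\E[z^\chi(y)-y]=\chi(y)\eps+o(\eps)$, and \eqref{eq:weak} follows by dominated convergence.

\emph{Step 3: conclusion.} The $\CF$-measurable variables form a weakly closed subspace of $L^2$, so $b$ is $\CF$-measurable. In the same way, $W(\cdot,t)-W(0,t)$ is $\CF$-measurable for every $t$. It remains to recover the additive constants. For $s<t$, the process $y\mapsto W(y,t)-W(y,s)$ is stationary, ergodic and, by F2, integrable. Its average over $[0,R]$ therefore converges to a deterministic number. This average differs from an $\CF$-measurable variable by exactly $W(0,t)-W(0,s)$, which is thus $\CF$-measurable too. \qed

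\subsection{Resampling thin strips}\label{sec:resample}

We turn to Proposition~\ref{prop:onesided}. By translation and scaling we may assume that $[s,t]=[0,1]$, and we may subtract $b(0)$ from $b$. It is enough to treat $P^+$. Indeed, reflection exchanges $P^+$ and $P^-$, and it leaves $\CG$ unchanged because the maximizer at each fixed point is a.s.\ unique.

Let $\mu$ be the drift of $b$. Let $B$ be a Brownian motion with drift $\mu+1$ and $B(0)=0$, independent of everything else. Let $f$ be the evolution from time $0$ of the function \eqref{eq:pair}. The proposition will be deduced from the following lemma.

\begin{lemma}\label{lem:es}
For each $y$, the variable $X=f(y,1)$ is measurable with respect to $\CG\vee\sigma(B)$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:onesided}]
Let $S'$ be a copy of $S$ which is conditionally independent of $S$ given $\CG$, with $B$ independent of both and of $\CG$. Put $F=b+S(\cdot,y)$ and $F'=b+S'(\cdot,y)$. By F2, both tend to $-\infty$ quadratically. With $M(x)=\sup_{u\le x}(B-b)(u)$, Lemma~\ref{lem:es} says that a.s.
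\begin{equation}\label{eq:same}
\max(F+M)=\max(F'+M).
\end{equation}

Let $\eta>0$, and let $\chi\ge0$ be a nonzero smooth function supported in $(a-\eta,a)\setminus\{0\}$. For $k\in\N$, define $M_k$ in the same way as $M$, with $B+k\chi$ in place of $B$. By the Cameron--Martin theorem, \eqref{eq:same} also holds a.s.\ for every $M_k$. Let $m_k=M_k(a)$, which tends to $\infty$. The function $M_k-m_k$ tends to $-\infty$ uniformly on $(-\infty,a-\eta]$. It is nonpositive on $[a-\eta,a]$. On $[a,\infty)$ it lies between $0$ and $(M-m_k)_+$, where $M$ grows at most linearly. Therefore
\[ \max_{x\ge a}F(x)\le\max(F+M_k)-m_k\le\max_{x\ge a-\eta}F(x)+o(1)\quad\text{as } k\to\infty, \]
and likewise for $F'$. It follows that $\max_{x\ge a}F\le\max_{x\ge a-\eta}F'$. Letting $\eta\to0$ and exchanging $F$ and $F'$, we get $\max_{x\ge a}F=\max_{x\ge a}F'$ a.s. Thus $P^+(a,y)$ agrees with a conditionally independent copy of itself given $\CG$, and so it is $\CG$-measurable.
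\end{proof}

To prove Lemma~\ref{lem:es} we cut time into strips of height $\eps$. Resampling one strip changes passage times by about $\eps^{1/3}$. It cannot decrease $X$ unless the optimal path for $f$ departs from the tree of $h$ in that strip. The next lemma shows that there are only about $\eps^{-1/3}$ such strips,  which is far fewer than the $\eps^{-2/3}$ that would be needed to produce a fluctuation of order one.

\begin{lemma}\label{lem:crossing}
Fix $m,\eta>0$. Let $(b,f)$ be a stationary pair with drifts in $[-m,m]$, independent of $\CL$, and let $z$ be the maximizer of $f+S(\cdot,0)$. Then
\[ \p[f-b\text{ is not constant on }[z-\delta,z+\delta]]\le C\delta^{1-\eta}\quad\text{for all }\delta>0, \]
where $C$ depends only on $m$ and $\eta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:es}]
Let $\eps=1/n$ and $t_i=i\eps$. For $1\le i\le n$, set
\[ S_i=\CL(\cdot,t_{i-1};\cdot,t_i),\qquad D_i=\big(h(\cdot,t_i),\,Z^h_{t_{i-1},t_i}\big). \]
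Let $\CG_n=\sigma(b,B,D_1,\dots,D_n)\subseteq\CG\vee\sigma(B)$.

\emph{Step 1: conditional independence.} The pair $D_i$ is a function of $h(\cdot,t_{i-1})$ and $S_i$. Moreover $S_i$ is independent of $(b,B,S_1,\dots,S_{i-1})$. We can therefore sample everything in the following order: first $b$ and $B$; then $D_1,\dots,D_n$ successively, each from its conditional law given $h(\cdot,t_{i-1})$; and then, independently, each $S_i$ from its conditional law given $h(\cdot,t_{i-1})$ and $D_i$. In particular $S_1,\dots,S_n$ are conditionally independent given $\CG_n$.

Let $S_i'$ be a conditionally independent copy of $S_i$ given $\CG_n$. It has the same law as $S_i$, and it produces the same $D_i$ from $h(\cdot,t_{i-1})$. The variable $X$ is a function of $b,B,S_1,\dots,S_n$; let $X_i$ be its value when $S_i$ is replaced by $S_i'$. The Efron--Stein inequality gives
\begin{equation}\label{eq:es}
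\E[\Var(X\,|\,\CG\vee\sigma(B))]\le\E[\Var(X\,|\,\CG_n)]\le\sum_{i=1}^n\E[(X-X_i)_+^2].
\end{equation}

\emph{Step 2: the effect of one strip.} Let $u_n=y$, and for $i<n$ let $u_i$ be the a.s.\ unique maximizer of $f(\cdot,t_i)+\CL(\cdot,t_i;y,1)$. By F1, $u_{i-1}$ is then the unique maximizer of $f(\cdot,t_{i-1})+S_i(\cdot,u_i)$, and $X=f(u_0,0)+\sum_iS_i(u_{i-1},u_i)$. Using the same points as a competitor for $X_i$, we get
\begin{equation}\label{eq:influence}
X-X_i\le S_i(u_{i-1},u_i)-S_i'(u_{i-1},u_i).
\end{equation}

Let $\eta=1/20$ and $\delta=\eps^{2/3-\eta}$. Let $G_i$ be the event that:
\begin{enumerate}[(a)]
\item $|u_i|\le1/\eps$;
\item both $Z^h_{t_{i-1},t_i}$ and $Z^f_{t_{i-1},t_i}$ move each point of $[-1/\eps,1/\eps]$ by at most $\delta/2$;
\item both $S_i(x,x')$ and $S_i'(x,x')$ are within $\eps^{1/3-\eta}/2$ of $-(x-x')^2/\eps$ for all $x,x'\in[-2/\eps,2/\eps]$.
\end{enumerate}
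Then $\p[G_i^c]$ is superpolynomially small in $\eps$, uniformly in $i$. For (a) this follows from F5 and Lemma~\ref{lem:disp}. For (b) we apply the same lemma on a grid of mesh $\delta/4$ and use monotonicity. For (c) it follows from F2 and scaling. On $G_i$, the right side of \eqref{eq:influence} is at most $\eps^{1/3-\eta}$.

Let $A_i$ be the event that $(f-h)(\cdot,t_{i-1})$ is not constant on $[u_{i-1}-\delta,u_{i-1}+\delta]$. We claim that the right side of \eqref{eq:influence} vanishes on $G_i\setminus A_i$. To see this, let $z=Z^h_{t_{i-1},t_i}(u_i)$. By (b), $|z-u_{i-1}|\le\delta$, so $(f-h)(\cdot,t_{i-1})$ takes the same value at $z$ and at $u_{i-1}$. Since $z$ maximizes $h(\cdot,t_{i-1})+S_i(\cdot,u_i)$, it also maximizes $f(\cdot,t_{i-1})+S_i(\cdot,u_i)$. Hence $z=u_{i-1}$. As $S_i$ and $S_i'$ produce the same $D_i$, we conclude that
\[ S_i(u_{i-1},u_i)=h(u_i,t_i)-h(u_{i-1},t_{i-1})=S_i'(u_{i-1},u_i). \]

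\emph{Step 3: summation.} By F5, the functions $h(\cdot,t_{i-1})$ and $f(\cdot,t_{i-1})$ form a stationary pair which is independent of $\CL(\cdot,t_{i-1};y,1)$. Recenter at $y$ and rescale $[t_{i-1},1]$ to $[0,1]$. This multiplies the drifts by $(1-t_{i-1})^{1/3}\le1$, and Lemma~\ref{lem:crossing} yields
\[ \p[A_i]\le C\big(\delta(1-t_{i-1})^{-2/3}\big)^{1-\eta},\qquad\text{so}\qquad\sum_{i=1}^n\p[A_i]\le C\eps^{-1}\delta^{1-\eta}. \]
The variables $X$ and $X_i$ have the same law, with finite fourth moment by F2. By the Cauchy--Schwarz inequality, the events $G_i^c$ contribute $o(1)$ in total to \eqref{eq:es}. The right side of \eqref{eq:es} is therefore at most
\[ C\eps^{2/3-2\eta}\cdot\eps^{-1}\cdot\eps^{(2/3-\eta)(1-\eta)}+o(1)\le C\eps^{1/7}+o(1). \]
Letting $n\to\infty$ shows that the conditional variance of $X$ vanishes.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:crossing}}\label{sec:crossing}

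We may assume that $\delta$ is small. Write $V=S(\cdot,0)$. By the reflection symmetry in F5, we may suppose that, up to an additive constant,
\begin{equation}\label{eq:reflected}
(b-f)(x)=\sup_{u\ge x}(B-f)(u),
\end{equation}
where $f,B,V$ are independent and $B$ is a Brownian motion with the same drift as $b$. Set
\[ R=(\log\delta^{-1})^{2/5},\qquad\omega=\delta^{1/2}\log\delta^{-1}. \]
By Lemma~\ref{lem:disp}, $\p[|z|>R-1]$ is superpolynomially small in $\delta$.

Fix $x_0\in\delta\Z\cap[-R,R]$. For $u\in[-1,1]$ let $\bar f(u)=f(x_0+u)-f(x_0)$, and define $\bar B,\bar V$ in the same way. By F1, $\bar V$ has the law of $V(u)-V(0)-2x_0u$. Let $\p_0$ be the law under which $\bar f,\bar B,\bar V$ are independent driftless Brownian motions. By F3, Girsanov's theorem and H\"older's inequality, for each $p>1$ and each event $H$ determined by these three functions,
\begin{equation}\label{eq:holder}
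\p[H]\le C_pe^{C_pR^2}\,\p_0[H]^{1/p}=\delta^{-o(1)}\,\p_0[H]^{1/p}.
\end{equation}
In particular, outside an event of superpolynomially small probability, all of $|\bar f|,|\bar B|,|\bar V|$ are at most $\omega$ on $[-\delta,2\delta]$.

Suppose that these bounds hold, that $z\in[x_0,x_0+\delta)$, and that $f-b$ is not constant on $[z-\delta,z+\delta]$. Since $z$ maximizes $f+V$, we have $\bar f+\bar V\le2\omega$ on $[-1,1]$. By \eqref{eq:reflected}, the supremum of $B-f$ over $[x_0-\delta,\infty)$ is attained in $[x_0-\delta,x_0+2\delta]$. Hence $\bar B-\bar f\le2\omega$ on $[0,1]$. So the following event occurs:
\[ H=\{\bar B-2\omega\le\bar f\le-\bar V+2\omega\text{ on }[0,1]\}\cap\{\bar f+\bar V\le2\omega\text{ on }[-1,0]\}. \]
Under $\p_0$ the two events on the right are independent. The first says that three independent Brownian motions, started at spacing $2\omega$, remain ordered for unit time. By the Karlin--McGregor formula its probability is at most $C\omega^3$; see \cite{gr}. The second has probability at most $C\omega$ by the reflection principle. Thus $\p_0[H]\le C\omega^4=\delta^{2-o(1)}$.

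We now apply \eqref{eq:holder} and sum over the $O(R/\delta)$ values of $x_0$. The probability in the lemma is at most $\delta^{2/p-1-o(1)}$, and taking $p$ close to $1$ completes the proof. \qed

\end{document}
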